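\documentclass{amsart}

\usepackage{amsmath, amssymb, amsthm, mathtools, enumerate}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Cu}{\operatorname{Cu}}
\newcommand{\her}{\operatorname{her}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\norm}[1]{\lVert {#1}\rVert}
\newcommand{\ndim}[1]{\operatorname{dim}_\mathrm{nuc}({#1})}

\title{Nuclear dimension of $C^*$-algebras with polynomial growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

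\begin{document}

\begin{abstract}
We prove that a $C^*$-algebra containing a dense $^*$-subalgebra of Gelfand--Kirillov dimension $d<\infty$ has nuclear dimension at most $2\lfloor d\rfloor+3$. Nothing is assumed about its ideals, traces, or representations.
\end{abstract}

\maketitle

\renewcommand{\thethm}{\Alph{thm}}
\section*{Introduction}

Nuclear dimension, due to Winter and Zacharias \cite{WZ10}, counts the overlapping finite dimensional pieces needed to approximate a $C^*$-algebra. For $C(X)$ it recovers the covering dimension of $X$, and for simple $C^*$-algebras its finiteness is the regularity hypothesis of the classification theorem.

The relationship between nuclear dimension and other regularity properties is now well understood. For separable, simple, nuclear, non-elementary $C^*$-algebras, finite nuclear dimension is equivalent to $\cZ$-stability \cite{CETWW21,CE20}, and also to strict comparison \cite{T26,EHSSTW26,OA26a}. The first equivalence was extended in \cite{OA26b} to all separable, nuclear $C^*$-algebras without elementary subquotients.

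These theorems do not tell us which $C^*$-algebras given by generators and relations are regular. They also leave out algebras with elementary subquotients, which are common among examples. Bounds for such algebras have been found one class at a time. Faurot and Schafhauser used the ideal structure of graph $C^*$-algebras to obtain the bound $2$ under Condition~(K) in \cite{FS23}, and with Evington they removed that condition in \cite{EFS26}. Eckhardt, Gillaspy, and McKenney treated finitely generated virtually nilpotent groups in \cite{EGM19}, using their representation theory.

In this paper we bound nuclear dimension by a purely algebraic invariant. An algebra has \emph{Gelfand--Kirillov dimension} at most $d$ if, for each finite subset and each $\epsilon>0$, the words of length at most $n$ in that subset span a space of dimension $O(n^{d+\epsilon})$. For the coordinate ring of an affine variety, this is the dimension of the variety. Kirchberg and Vaillant proved in \cite{KV92} that a $C^*$-algebra of polynomial, or even subexponential, growth is nuclear. We show that the degree of growth controls the dimension, as it does in the commutative case.

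\begin{thm}\label{thmA}
If a $C^*$-algebra $A$ has a dense $^*$-subalgebra of Gelfand--Kirillov dimension at most $d<\infty$, then
$$\ndim{A}\leq 2\lfloor d\rfloor+3.$$
\end{thm}

The algebras $C([0,1]^d)$ show that the bound must grow at least linearly. We do not know whether it can be lowered to $\lfloor d\rfloor$.

Theorem~\ref{thmA} applies to every $C^*$-completion of a given $^*$-algebra. It covers twisted $C^*$-algebras of finitely generated virtually nilpotent groups, all compact quantum groups whose Hopf algebras have finite Gelfand--Kirillov dimension, and all bounded representations of noncommutative deformations of real varieties that preserve growth. Among finite graphs it covers those whose cycles are pairwise disjoint \cite{AAJZ12}, the opposite extreme to Condition~(K). By \cite{OA26b}, a separable algebra as in Theorem~\ref{thmA} is $\cZ$-stable precisely when it has no elementary subquotients.

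The main way in which growth enters the proof is the following comparison theorem.

\begin{thm}\label{thmB}
There is an integer $K$, and for each $d$ an integer $m$, with the following property. Let $A$ be as in Theorem~\ref{thmA} and let $a,b_1,\dots,b_m\in (A\otimes\cK)_+$. If $K d_\tau(a)\leq d_\tau(b_i)$ for all $i$ and all lower semicontinuous traces $\tau$, then $a\precsim b_1\oplus\dots\oplus b_m$.
\end{thm}

To prove Theorem~\ref{thmB}, we construct a random element of polynomial complexity that moves $a$ into $b_i$ with polynomially small expected error. Independent trials multiply these errors, while polynomial growth converts an estimate in expectation into a norm estimate at a fixed polynomial cost. A related passage from $2$-norms to operator norms is used by Dykema, Haagerup, and R{\o}rdam in \cite{DHR97}.

For Theorem~\ref{thmA}, we remove the elementary subquotients of $A$ a little at a time. Infinitely many steps are needed, and we keep the number of colors bounded by reusing them, in the spirit of Brake and Winter \cite{BW19}. What is never removed forms a generalized inductive limit $B$ with no elementary subquotients. Theorem~\ref{thmB} and Thiel's work on ranks \cite{T26} show that $B$ is pure, so the theorems of \cite{OA26a,OA26b} approximate it with two colors. These three recent preprints are used as black boxes, in the forms stated in Section~\ref{sec:prelim}.

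Section~\ref{sec:prelim} also develops the estimates coming from growth. Theorem~\ref{thmB} is proved in Section~\ref{sec:thmB}. Section~\ref{sec:pure} gives a criterion for pureness, Section~\ref{sec:elem} treats elementary subquotients, and Section~\ref{sec:thmA} contains the proof of Theorem~\ref{thmA}.

\setcounter{thm}{0}
\numberwithin{thm}{section}
\numberwithin{equation}{section}

\section{Preliminaries}\label{sec:prelim}

Recall that $\ndim{A}\leq n$ if the identity of $A$ is a point-norm limit of maps $\sum_{i=0}^n\phi_i\psi_i$, where the $\psi_i$ are completely positive, contractive (cpc) maps into finite dimensional $C^*$-algebras and the $\phi_i$ are cpc order zero maps. We write $A_\infty=\ell^\infty(A)/c_0(A)$ and $\her(a)=\overline{aAa}$, and we let $\iota$ be the identity function on $[0,1]$. Cones over finite dimensional $C^*$-algebras are projective \cite{L97}, so order zero maps from such algebras lift.

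For $x$ in the Cuntz semigroup $\Cu(A)$, let $\widehat x$ be the induced function on the functionals of $\Cu(A)$, and let $\infty x=\sup_n nx$. When $A$ is nuclear, these functionals are the maps $d_\tau$ for lower semicontinuous traces $\tau$ (see \cite{ERS11}). We use the standard facts about the cutdowns $(a-\epsilon)_+$ freely. We also need the following, from \cite[Lemma~2.2.5 and Proposition~2.2.6]{R13} and \cite{RW10}. Suppose $x'\ll x$.
\begin{enumerate}
\item[(R1)] If $\widehat x\leq t\widehat y$ and $0<t<t'$, then $\widehat{x'}\leq t'\widehat{y'}$ for some $y'\ll y$.
\item[(R2)] If $(k+1)\widehat x\leq\widehat y$, then $nkx'\leq ny$ for some $n\geq1$.
\item[(O5)] If $x\leq y$, then $x'+c\leq y\leq x+c$ for some $c$.
\end{enumerate}

\begin{thm}\label{blackbox}
Let $B$ be a separable, nuclear $C^*$-algebra. Suppose there is an integer $M$ such that, in $\Cu(B)$,
\begin{enumerate}[(i)]
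\item if $\widehat x\leq\widehat{y_i}$ for $1\leq i\leq M$, then $x\leq y_1+\dots+y_M$;
\item if $x'\ll x$ and $k\geq1$, there is $z$ with $kz\leq x$ and $x'\leq M(k+1)z$.
\end{enumerate}
Then $\ndim{B}\leq1$.
\end{thm}

\begin{proof}
By \cite[Theorem~5.7]{APTV24}, $B$ is pure; that is, $\Cu(B)$ is almost unperforated and almost divisible. Hence $\Cu(B)$ is a semimodule over $\Cu(\cZ)$ by \cite[Theorem~7.3.8]{APT18}. Multiplying by a soft number between $1/(k+1)$ and $1/k$, we find for each $x$ and $k$ some $u$ with $ku\leq x\leq(k+1)u$. A separable, nuclear $C^*$-algebra with this property and almost unperforation is $\cZ$-stable \cite[Theorem~1.2]{OA26a}. Finally, $\ndim{B\otimes\cZ}\leq1$ for every separable, nuclear $B$ by \cite{OA26b}.
\end{proof}

\begin{thm}[{\cite[Theorem~4.2]{T26}}]\label{thiel}
Let $B$ be nuclear. Suppose that for all $x'\ll x$ in $\Cu(B)$ there is $z$ with $2\widehat z\leq\widehat x$ and $x'\leq\infty z$. Then for all $x'\ll x$ and $k\geq2$ there is $z$ with $k\widehat z\leq\widehat x$ and $\widehat{x'}\leq(k+1)\widehat z$.
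\end{thm}

We now turn to growth. A unital $C^*$-algebra $A$ has \emph{growth at most $d$} if it is generated by a finite dimensional self-adjoint subspace $V\ni1$ such that $\dim V_n=O(n^d)$. Here $V_n$ is the span of the products of $n$ elements of $V$, and $V_0=\C1$. The condition passes to quotients and matrix algebras, and $C([0,1],A)$ has growth at most $d+1$. Such algebras are nuclear \cite{KV92}.

An algebra as in Theorem~\ref{thmA} has a unitization which is an inductive limit of algebras of growth at most $d+\epsilon$, for any $\epsilon>0$. By the permanence properties of nuclear dimension \cite[Section~2]{WZ10} and the continuity of $\Cu$, it suffices to treat these. \emph{From now on, $A$ is unital with growth at most $d$, and $s\geq2d$ is a fixed positive integer.}

Call $x\in A$ \emph{smooth} if $\dist(x,V_n)=O(n^{-k})$ for all $k$. The smooth elements form a dense $^*$-subalgebra. It is closed under $C^\infty$ functional calculus of self-adjoint elements: approximate $x$ from $V_n$ and the function by a polynomial of degree $n$.

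Let $E$ be a unital $C^*$-algebra. A lower semicontinuous, $^*$-invariant seminorm $\ell\colon M_{N+1}(E)\to[0,\infty]$ is \emph{admissible} if it vanishes on scalar matrices and
$$\ell(xy)\leq2^{s+1}\big(\norm x\ell(y)+\ell(x)\norm y\big).$$
We view $E$, $M_{1,N}(E)$, and $M_N(E)$ as blocks of $M_{N+1}(E)$. There are two examples. The first, for $E=A$, is
$$\ell_V(x)=\sup_{n\geq1}n^s\dist\big(x,M_{N+1}(V_{n-1})\big),$$
which is finite on smooth elements. The second, for $E=B(H)$, is the Hilbert--Schmidt norm $\norm{[x,1\otimes P]}_2$, where $P$ is a fixed self-adjoint operator.

\begin{lem}\label{calculus}
Let $\ell$ be admissible. For contractions $x_1,\dots,x_R$, we have $\ell(x_1\cdots x_R)\leq CR^{s+2}\max_i\ell(x_i)$. For $x=x^*$ with $\norm x\leq t_0$ and a smooth function $f$ on $[-t_0-1,t_0+1]$, we have $\ell(f(x))\leq C\norm f_{C^{s+4}}\,\ell(x)$. The constants depend only on $s$ and $t_0$.
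\end{lem}

\begin{proof}
The first claim follows by splitting the product in half repeatedly. The power series gives $\ell(e^{itx})\leq C\ell(x)$ for $|t|\leq1$, and so $\ell(e^{itx})\leq C(1+|t|)^{s+2}\ell(x)$ for all $t$. Now cut off $f$ and use Fourier inversion.
\end{proof}

A \emph{formula} $\mathsf F(p)$ is an expression built from a positive contraction $p\in M_N(E)$ and scalar matrices by $^*$-algebra operations and smooth functional calculus. It has \emph{cost} at most $\lambda$ if $\ell(\mathsf F(p))\leq\lambda\ell(p)$ for all $E$, $p$, and admissible $\ell$. In that case, taking $P$ to be the flip of $H\oplus H$ shows that
\begin{equation}\label{lip}
\norm{\mathsf F(p)-\mathsf F(p')}_2\leq\lambda\norm{p-p'}_2 .
\end{equation}
All random elements below take finitely many values. We write $\tr_N(a)=\sum_ia_{ii}\in E$ for $a\in M_N(E)$.

\begin{lem}\label{product}
Let $m>c\geq 0$. Suppose that for each large $n$ we have independent random elements $T_1,\dots,T_m$ of $A$ with
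$$\norm{T_i}\leq Cn,\qquad\ell_V(T_i)\leq Cn^c,\qquad\norm{\E\,T_i^*T_i}\leq C/n .$$
Then $\E\norm{T_1\cdots T_m}\to0$ as $n\to\infty$.
\end{lem}

\begin{proof}
We first recall the determinant argument of Kiefer and Wolfowitz \cite{KiW60}. Let $W\subset A$ have dimension $q$. Choose a state $\omega$ maximizing the determinant of the Gram matrix $G_\omega$ of the form $\omega(y^*y)$ on $W$. Differentiating toward another state $\omega'$ gives $\Tr(G_\omega^{-1}G_{\omega'})\leq q$. Thus $\norm y^2\leq q\,\omega(y^*y)$ on $W$, and $\E\norm y^2\leq q\norm{\E\,y^*y}$ for every random $y\in W$.

Approximate each $T_i$ within $n^{-m}$ by some $T_i'\in V_j$, where $j=O(n^{(c+m)/s})$. The product $y=T_1'\cdots T_m'$ is within $O(1/n)$ of $T_1\cdots T_m$. It lies in $V_{mj}$, which has dimension $O(n^{(c+m)/2})$. By independence, $\norm{\E\,y^*y}=O(n^{-m})$. Hence $\E\norm y^2=O(n^{(c-m)/2})$.
\end{proof}

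The next lemma adapts the entropy criterion for random walks on groups \cite{KaV83}.

\begin{lem}\label{walk}
Let $h_1,\dots,h_q\in A$ be smooth self-adjoint contractions. For each $R\geq2$ there is a random unitary $w$, distributed as $w^*$ and always a product of at most $R$ of the $e^{\pm ih_j}$, such that $\Phi(y)=\E\,w^*yw$ has the following property. For each state $\omega$, there are finite rank projections $(P_t)_{t>0}$ in its GNS representation with
$$\omega\Phi=\int_0^\infty\Tr(P_t\,\cdot\,)\,dt,\qquad\int_0^\infty\norm{[h_j,P_t]}_2^2\,dt\leq CR^{-1/5},$$
where $C$ does not depend on $R$ or $\omega$. Moreover, for $x,y\in A$,
\begin{equation}\label{almosttrace}
|\omega\Phi(xy-yx)|\leq2\norm y\Big(\int_0^\infty\norm{[x,P_t]}_2^2\,dt\Big)^{1/2}.
\end{equation}
\end{lem}

\begin{proof}
Run the random walk whose steps $u$ are uniform in $\{1,e^{\pm ih_1},\dots,e^{\pm ih_q}\}$, and let $w$ be its position at a uniformly random time in $\{0,\dots,R-1\}$. Let $\xi$ be the GNS vector and let $\rho_k$ be the density matrix obtained from $\xi$ after $k$ steps.

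By smoothness, each word of length $k$ is within $O(1/k)$ of $V_{k^2}$. So $\rho_k$ has mass $1-O(k^{-2})$ on $V_{k^2}\xi$, and its rank is at most $(2q+1)^k$. Pinching by the projection onto $V_{k^2}\xi$ does not decrease von Neumann entropy, so $S(\rho_k)=O(\log(k+1))$. The increment $S(\rho_{k+1})-S(\rho_k)$ is the average relative entropy of $u\rho_ku^*$ with respect to $\rho_{k+1}$. Since $1$ is one of the steps, Pinsker's inequality gives
$$\norm{u\rho_ku^*-\rho_k}_1^2\leq C\big(S(\rho_{k+1})-S(\rho_k)\big)$$
for every step $u$. The density matrix $\rho=R^{-1}\sum_{k<R}\rho_k$ of $\omega\Phi$ therefore satisfies $\norm{u\rho u^*-\rho}_1\leq C(R^{-1}\log R)^{1/2}$.

Put $P_t=1_{(t,\infty)}(\rho)$. By \cite[Lemma~1.2.6]{C76} and the Powers--St{\o}rmer inequality, $\int\norm{[u,P_t]}_2^2\,dt\leq2\norm{u\rho u^*-\rho}_1^{1/2}$. Also,
\begin{equation}\label{log}
\norm{[h,P]}_2\leq2\norm{[e^{ih},P]}_2
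\end{equation}
for any self-adjoint contraction $h$ and any Hilbert--Schmidt operator $P$, because $|t-t'|\leq2|e^{it}-e^{it'}|$ on $[-1,1]$. This proves the estimate. For \eqref{almosttrace}, use $\norm{[x,P_t]}_1\leq(2\Tr P_t)^{1/2}\norm{[x,P_t]}_2$ and $\int\Tr P_t\,dt=1$.
\end{proof}

Lastly, we record how inequalities in $\Cu(A)$ produce smooth data.

\begin{lem}\label{witness}
Given $a\in A_+$ and $\epsilon>0$, there are $a'\in A_+$ and a smooth positive contraction $u$ with $(a-\epsilon)_+\precsim a'$ and $ua'=a'$, such that the following holds. If $b\in A_+$ and $nK[a]\leq n[b]$ for some $n,K\geq1$, then there are $b'\precsim b$ and a smooth column $x$, with entries in $\overline{b'A}$, such that
$$\norm{x^*x-u^2}\leq1/8,\qquad\tr_N(xx^*)\leq2/K,$$
where $N$ is the length of $x$. For finitely many $a$ and a single $b$, the same $b'$ may be used.
\end{lem}

\begin{proof}
Take $a'$ and $u$ to be suitable functions of a smooth self-adjoint element close to $a$, with $u\precsim(a-\delta)_+$ for some $\delta>0$. Then there is $X\in M_{n,nK}(A)$ with $X^*X=u^2\otimes1$ and $XX^*\in M_n(\her(b))$. The entries of $(nK)^{-1/2}X$ form a column $x_0$ with $x_0^*x_0=u^2$ and $\tr_N(x_0x_0^*)\leq1/K$. Choose a smooth function $\chi\geq0$, vanishing near $0$, with $\chi(b)x_0$ close to $x_0$. Let $b'=\chi(b_0)$ for a smooth self-adjoint $b_0$ close enough to $b$, and let $x$ be $b'$ times a smooth column close to $x_0$.
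\end{proof}

\section{Proof of Theorem \ref{thmB}}\label{sec:thmB}

We begin with a statement about matrices, in which growth plays no role. Let $M$ be a full matrix algebra with normalized trace $\tau$. We extend $\tau$ to matrices over $M$ without normalizing, and in the next proposition $\norm\cdot_2$ refers to $\tau$. The point is that the error decays exponentially while the cost grows only exponentially.

\begin{prop}\label{matching}
There are an absolute constant $\eta_0>0$ and a constant $\Lambda$ depending only on $s$ with the following property. For all $N$ and $k$, there is a random formula $Z_k(p)$ of cost at most $C_N\Lambda^k$ whose values are $1\times N$ contractions with right support under the support of $p$. If $p\in M_N(M)$ is a projection with $\tr_N(p)\leq\eta_0$, then
$$\E\,\tau(p-Z_k^*Z_k)\leq2^{-k}.$$
\end{prop}

\begin{proof}
Fix a smooth function $h\colon[0,\infty)\to[0,2]$ with $th(t)^2\leq1$ everywhere and $th(t)^2=1$ for $t\geq1/2$. Write $\Theta(W)=Wh(W^*W)$, which is always a contraction. Let $g$ be a uniformly random row in $\{\pm1,\pm i\}^N$ and put $v=\Theta(gp)$. For a row contraction $Z$, let $\nu(Z)$ be the distribution of $e^{iH}$, where $H$ is the real or imaginary part of $Zv^*$, each with probability $1/2$.

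\emph{The construction.} We define $Z_k$ together with two distributions $\lambda_k,\mu_k$ of unitaries. Start with $Z_0=0$ and with $\lambda_0=\mu_0$ the point mass at $1$. Given these at step $k$, sample a fresh $v$ and an independent $w$ from $\lambda_k$, and set
$$D_k=p-Z_k^*Z_k,\qquad Z_{k+1}=\Theta(Z_k+wvD_k).$$
Let $\nu$ give mass $1/2$ to $1$ and divide the rest equally among $\lambda_k$, $\mu_k$, $\nu(Z_k)$, $\nu(Z_{k+1})$, and their images under inversion. For an absolute constant $T$ chosen below, put
$$\mu_{k+1}=\nu^{*T},\qquad\lambda_{k+1}=\lambda_k*\mu_{k+1}.$$
Each new element comes from $p$, $v$, and the elements of the previous step by a bounded number of operations on elements of norm at most $4$. Only the cost of $v$ depends on $N$. So Lemma~\ref{calculus} gives the bound on cost, and the claim about supports follows by induction.

Now let $p$ be a projection with $\tr_N(p)\leq\eta_0\leq1/8$. In the rest of this proof, $C$ denotes absolute constants.

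\emph{Averages of $v$.} We have $\E\,pg^*gp=p$ and $\E\,g^*(gpg^*)g\leq p+\tr_N(p)\otimes1$, so $\E(pg^*gp-p)^2\leq\eta_0p$. Since $1-th(t)^2\leq4(t-1)^2$ and $h\leq 2$, this gives
\begin{equation}\label{v}
\E(p-v^*v)\leq4\eta_0p,\qquad\E\,vv^*\leq4\eta_0 .
\end{equation}

\emph{A dual norm.} For a distribution $\mu$ of unitaries $u\in M$, define
$$\Phi_\mu(y)=\E\,u^*yu,\quad\cE_\mu(f)=\E\norm{[u,f]}_2^2,\quad\norm r_\mu=\sup\{|\tau(rf)|:\cE_\mu(f)\leq1\}.$$
Then $\norm r_2\leq2\norm r_\mu$ and $\norm{\Phi_\mu(y)-y}_\mu\leq\norm y_2$. If $\nu\geq t\mu$, then $\norm r_\nu\leq t^{-1/2}\norm r_\mu$. For $\nu$ as in the construction, $\Phi_\nu$ is a positive contraction on $L^2(M,\tau)$ and $\cE_\nu(f)=2\langle(1-\Phi_\nu)f,f\rangle$. The inequality $t^{2T}/(1+t+\dots+t^{T-1})\leq1/T$ on $[0,1]$ then yields
\begin{equation}\label{smoothing}
\norm{\Phi_\nu^T(r)}_{\nu^{*T}}\leq T^{-1/2}\norm r_\nu .
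\end{equation}
Write $Y_k=Z_kv^*$ for an independent copy of $v$, and let $\E_v$ average over that copy. Put
$$e_k=\E_v[Y_k,Y_k^*],\qquad r_k=\Phi_{\lambda_k}(e_k),\qquad\delta_k=\norm{r_k}_{\mu_k}.$$
By \eqref{v}, $Z_kZ_k^*\leq2\E_vY_kY_k^*\leq2e_k+8\eta_0$. Therefore
\begin{equation}\label{occupancy}
\Phi_{\lambda_k}(Z_kZ_k^*)\leq2r_k+8\eta_0 .
\end{equation}

\emph{The defect.} Condition on the first $k$ steps and drop the subscripts on $Z_k$ and $D_k$. For $W=Z+wvD$, we have $W^*W=p-D+D^2+X$, where
$$X=-D(p-v^*v)D+Z^*wvD+Dv^*w^*Z .$$
As $p-D+D^2\geq\frac34p$, the spectral projection of $W^*W$ for $[0,1/2)$ in the corner $p$ has trace at most $16\norm X_2^2$. This projection dominates $D_{k+1}$. By \eqref{v}, the first term of $X$ has mean square $2$-norm at most $4\eta_0\tau(D)$. The element $y=\E\,vD^2v^*$ is a positive contraction with $\tau(y)\leq\tau(D)$, so \eqref{occupancy} gives
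$$\E\norm{Z^*wvD}_2^2=\tau\big(\Phi_{\lambda_k}(ZZ^*)y\big)\leq8\eta_0\tau(D)+4\delta_k\tau(D)^{1/2}.$$
Hence the conditional expectation satisfies
\begin{equation}\label{rec1}
\E\,\tau(D_{k+1})\leq C\big(\eta_0\tau(D_k)+\delta_k\tau(D_k)^{1/2}\big).
\end{equation}

\emph{The error $\delta_k$.} For every outcome, $\norm X_2\leq3\norm D_2$ and $\norm{\Theta(W)-W}_2\leq C\norm{W^*W-p}_2$. Thus $\norm{Z_{k+1}-Z_k}_2\leq C\tau(D_k)^{1/2}$. The difference
$$e=e_{k+1}-e_k=\E_v\big([Y_{k+1}-Y_k,Y_{k+1}^*]+[Y_k,Y_{k+1}^*-Y_k^*]\big)$$
therefore has $\norm e_2\leq C\tau(D_k)^{1/2}$. Using $\tau([x,y]f)=\tau(x[y,f])$ and \eqref{log}, we also get $\norm e_\nu\leq C\tau(D_k)^{1/2}$. Now
$$r_{k+1}=\Phi_\nu^T\big(r_k+e+(\Phi_{\lambda_k}(e)-e)\big),$$
so \eqref{smoothing} gives
\begin{equation}\label{rec2}
\delta_{k+1}\leq CT^{-1/2}\big(\delta_k+\tau(D_k)^{1/2}\big).
\end{equation}

Fix one constant $C\geq2$ for \eqref{rec1} and \eqref{rec2}. Take $\eta_0=1/(4C)$ and $T$ large. Since $\delta_0=0$, induction and the Cauchy--Schwarz inequality give $\E\,\tau(D_k)\leq2^{-k}$ and $(\E\,\delta_k^2)^{1/2}\leq2^{-k/2}/(4C)$.
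\end{proof}

Put $\eta=\min\{\eta_0/4,1/64\}$. The next lemma upgrades the tracial estimate to one in the operator order of $A$.

\begin{lem}\label{onetarget}
There is $c$, depending only on $s$, with the following property. Let $a\in M_N(A)$ be a smooth positive contraction with $\tr_N(a)\leq\eta$, and let $A_0$ be the $C^*$-algebra generated by its entries. For all large $n$, there is a random pair $Y\in M_{1,N}(A_0)$, $T\in M_N(A)$ such that
$$\norm T\leq Cn,\qquad\ell_V(T)\leq Cn^c,\qquad\norm{\E\,T^*T}\leq C/n,$$
with $C$ independent of $n$, and such that, in every representation, $T\zeta=\zeta$ whenever $a\zeta=\zeta$ and $Y\zeta=0$.
\end{lem}

\begin{proof}
Constants $C$ may now depend on $a$ and $N$, but every exponent of $n$ will depend only on $s$. Fix smooth functions $\chi,f_1,f_2$ with values in $[0,1]$ as follows: $\chi$ is $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$; $f_1$ is $1$ on $[0,\frac12]$ and $0$ on $[\frac34,1]$; and $f_2$ is $1$ on $[0,\frac14]$ and $0$ on $[\frac12,1]$.

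Choose $k$ with $n^2\leq2^k<2n^2$, and let $\delta=n^{-c_1}/4$ for an integer $c_1$. Choose $t$ uniformly from $\{\frac14,\frac14+\delta,\dots,\frac12-\delta\}$ and set
$$p=\chi((a-t)/\delta),\quad Z=Z_k(p),\quad\Delta=pf_1(Z^*Z)p,\quad F=f_2(ZZ^*).$$
These are random formulas in $a$ whose cost is polynomial in $n$. Note that $Z^*Z\leq4a$.

\emph{Matrices.} Suppose for the moment that $a$ is replaced by a positive contraction in $M_N(M)$ with $\tr_N(a)\leq\eta$. The projection $p_0=1_{(t,\infty)}(a)$ satisfies $\tr_N(p_0)\leq\eta_0$ and $\E\,\tau((p-p_0)^2)\leq4N\delta$. With $p_0$ in place of $p$, we would have $\Delta\leq4(p_0-Z^*Z)$. As a formula in $p$, $\Delta$ has cost at most $C\Lambda^k$. So Proposition~\ref{matching} and \eqref{lip} give, for $c_1$ large enough,
\begin{equation}\label{matrixbound}
\E\,\tau(\Delta)\leq Cn^{-2}.
\end{equation}

\emph{Transfer to $A$.} Apply Lemma~\ref{walk} to the real and imaginary parts of the entries of $a$, with $R=n^{c_2}$, to obtain $w$ and $\Phi$. Fix a state $\omega$ and let $P$ be one of the projections $1\otimes P_t$. The compression $PaP$ is a matrix of the kind just considered. Moreover, $a$ is within $\norm{[a,P]}_2$ of $PaP+P^\perp aP^\perp$ in Hilbert--Schmidt norm. If $\lambda$ is the cost of $\Delta$ as a formula in $a$, then \eqref{lip} and \eqref{matrixbound} give
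$$\E\Tr(P\Delta)\leq Cn^{-2}\Tr P+\lambda\norm{[a,P]}_2(\Tr P)^{1/2}.$$
Integrate over the family $(P_t)$. For $c_2$ large enough, we obtain
\begin{equation}\label{density}
\norm{\E\,\Phi(\tr_N\Delta)}\leq Cn^{-2}.
\end{equation}
Enlarging $c_2$, we also get from \eqref{almosttrace} that $\norm{\Phi(xy-yx)}\leq C\norm y/n$ whenever $x$ is $F^2$ or an entry of $Z$. In particular, for large $n$,
$$S\coloneqq\Phi(F^2)\geq1-4\Phi(ZZ^*)\geq1-4\Phi(\tr_NZ^*Z)-C/n\geq1/2 .$$
We also write $S$ for $S\otimes1\in M_N(A)$.

\emph{The pair $(Y,T)$.} Take independent copies $w_1,\dots,w_n$ of $w$ and independent uniform rows $g_1,\dots,g_n\in\{\pm1,\pm i\}^N$. Put $G_j=w_jg_j$ and $G=n^{-1/2}\sum_jG_j$. Define
$$Y=Z(Z^*Z-\tfrac12)_++FGp,\qquad T=(\Delta S\Delta+1-\Delta^2)^{-1}\Delta(S-G^*F^2G).$$
The inverse has norm at most $2$, so $\norm T\leq Cn$. Lemma~\ref{calculus} bounds $\ell_V(T)$ by a fixed power of $n$. The entries of $Y$ lie in $A_0$, which is an ideal of $A_0+\C1$, because $Y$ is unchanged on right multiplication by a function of $a$ vanishing at $0$.

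The two summands of $Y$ have orthogonal ranges. So if $a\zeta=\zeta$ and $Y\zeta=0$, then $p\zeta=\zeta$, $f_1(Z^*Z)\zeta=\zeta$, and $FG\zeta=0$. Hence $\Delta\zeta=\zeta$, and
$$\Delta(S-G^*F^2G)\zeta=(\Delta S\Delta+1-\Delta^2)\zeta.$$
This says that $T\zeta=\zeta$.

It remains to estimate $\E\,T^*T$. Condition on $t$ and $Z$, and expand $G^*F^2G=n^{-1}\sum_{j,l}G_j^*F^2G_l$. The diagonal terms are independent, with mean $S$ and norm at most $N$. The off-diagonal terms are mutually orthogonal in expectation, since the law of each $G_j$ is invariant under multiplication by $i$. With $y=\Phi(\tr_N\Delta^2)$, this gives
$$\E(T^*T\mid t,Z)\leq C/n+C\,\Phi(F^2yF^2)\otimes1 .$$
For a state $\omega$, the commutator estimate and the Cauchy--Schwarz inequality give
$$\omega\Phi(F^2yF^2)\leq|\omega\Phi(F^4y)|+C/n\leq\big(N\,\omega\Phi(y)\big)^{1/2}+C/n .$$
By \eqref{density}, the expectation of the right side is at most $C/n$.
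\end{proof}

\begin{prop}\label{comparison}
Let $K\geq4/\eta$. There is $m$, depending only on $s$, such that if $x,y_1,\dots,y_m\in\Cu(A)$ and $n_0Kx\leq n_0y_i$ for some $n_0\geq1$ and all $i$, then $x\leq y_1+\dots+y_m$.
\end{prop}

\begin{proof}
Take $m>c$, with $c$ from Lemma~\ref{onetarget}. After passing to compactly contained classes and to a matrix algebra over $A$, we may assume $x=[a]$ and $y_i=[b_i]$ with $a,b_i\in A_+$. Given $\epsilon>0$, Lemma~\ref{witness} provides $a'$ and $u$, and for each $i$ an element $b_i'$ and a column $x_i$. Put
$$W_i=x_i^*x_i+1-u^2,\qquad J_i=x_iW_i^{-1/2}.$$
Then $a_i=J_iJ_i^*$ is a smooth positive contraction with entries in $\her(b_i')$, and $\tr_N(a_i)\leq4/K\leq\eta$. If $u\xi=\xi$ in some representation, then $\zeta=x_i\xi$ satisfies $J_i^*\zeta=W_i^{1/2}\xi$ and $a_i\zeta=\zeta$.

Apply Lemma~\ref{onetarget} independently to each $a_i$, obtaining $(Y_i,T_i)$. Let $z_i=Y_ix_i\in\overline{b_i'A}$ and $\widetilde T_i=W_i^{-1/2}J_i^*T_ix_i\in A$. If $u\xi=\xi$ and $z_i\xi=0$, then $\widetilde T_i\xi=\xi$. By Lemma~\ref{product}, for large $n$ there is an outcome with $\norm{\widetilde T_1\cdots\widetilde T_m}<1$. For this outcome, $1-u+\sum_iz_i^*z_i$ has no kernel in any representation, so it is invertible. Multiplying on both sides by $(a')^{1/2}$ gives
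$$(a-\epsilon)_+\precsim a'\precsim\sum_iz_i^*z_i\precsim b_1\oplus\dots\oplus b_m.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
Take an integer $K\geq4/\eta+1$. By (R2), for each $x'\ll[a]$ there is $n_0$ with $n_0(K-1)x'\leq n_0[b_i]$ for all $i$. The conclusion of Proposition~\ref{comparison} passes to inductive limits and ideals, so $x'\leq\sum_i[b_i]$.
\end{proof}

\section{A Criterion for Pureness}\label{sec:pure}

We isolate three consequences of polynomial growth that will survive the limit taken in Section~\ref{sec:thmA}.

\begin{defi}\label{tame}
A $C^*$-algebra $E$ is \emph{$(m,K)$-tame} if the following hold in $\Cu(E)$.
\begin{enumerate}
\item[(C)] If $nKx\leq ny_i$ for some $n\geq1$ and all $1\leq i\leq m$, then $x\leq\sum_iy_i$.
\item[(G)] If $x_i'\ll x_i$ and $Kx_i\leq y$ for $1\leq i\leq r$, then there are $z$ and $n\geq1$ with $2nz\leq ny$ and $x_i'\leq\infty z$ for all $i$.
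\item[(F)] If $x'\ll x$ and $2x\leq x'+\infty y$, then $x\leq\infty y$.
\end{enumerate}
\end{defi}

Tameness clearly passes to ideals. The essential feature of (G) is that $K$ does not depend on $r$.

\begin{prop}\label{growthtame}
If $A$ has growth at most $d$, then $A$ is $(m,K)$-tame for some $m$ and $K$.
\end{prop}

\begin{proof}
Take $m>s+4$ as in Proposition~\ref{comparison}, and $K\geq\max\{4/\eta,\,3(8+128m)\}$. Then (C) holds.

\emph{Proof of {\rm(F)}.} Passing to the quotient by the ideal generated by $y$, we must rule out a class $x\neq0$ with $2x\leq x'\ll x$. Such an $x$ is compact. After passing to matrices, $x=[a]=[(a-\epsilon)_+]$ for some $a\in A_+$ and $\epsilon>0$. Let $u=f(a)$, where $0\leq f\leq1$ vanishes near $0$ and is $1$ on $[\epsilon,\infty)$. There are $t_1,t_2$ with $t_i^*t_j=\delta_{ij}u$ and $ut_i=t_i$. As in \cite{BC82}, $v=t_1+(1-u)^{1/2}$ is an isometry. The projection $p=1-vv^*$ lies in $\her(a)$ and satisfies $pt_2=t_2$. Hence $[p]=x$, and $p$ is properly infinite.

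After a small perturbation, $p$ and two isometries $s_1,s_2\in pAp$ with orthogonal ranges are smooth. Apply Lemma~\ref{walk} to the real and imaginary parts of the $s_i$ and to a state with $\omega(p)=1$. Then $\omega\Phi(p)=1$, so \eqref{almosttrace} gives $\omega\Phi(s_is_i^*)\to1$ as $R\to\infty$ for both $i$. This is impossible.

\emph{Proof of {\rm(G)}.} By (R2), it is enough to find $z$ with $3\widehat z\leq\widehat y$ and $x_i'\leq\infty z$, applied with slightly larger $x_i'$. We may assume $y=[b]$, $x_i=[a_i]$, and $x_i'\leq[(a_i-\epsilon)_+]$, with $a_i,b\in A_+$. Take $b'$ and columns $(x_{il})_l$ from Lemma~\ref{witness}, and put
$$\Phi_i(w)=\sum_lx_{il}wx_{il}^*,\qquad e_i=\sum_lx_{il}^*x_{il}.$$
Then $\norm{\Phi_i}\leq2/K$, $\norm{e_i}\leq9/8$, and $x_i'\leq[(e_i-\frac12)_+]$.

We first choose thresholds whose neighborhoods overlap little. Let $\delta=1/(4n)$ and choose $t_i$ independently and uniformly from $\{\frac14,\frac14+\delta,\dots,\frac12-\delta\}$. Let $\beta_i=\beta((e_i-t_i)/\delta)$, where $0\leq\beta\leq1$ is smooth, supported in $(-1,2)$, and equal to $1$ on $[0,1]$. The positive contractions $T_i=\frac K2\Phi_i(\beta_i)$ satisfy $\E\,T_i^2\leq3/n$ and $\ell_V(T_i)\leq Cn^{s+4}$. By Lemma~\ref{product}, as $n\to\infty$ there are outcomes for which all products $T_{i_1}\cdots T_{i_m}$ with $i_1<\dots<i_m$ tend to $0$. The polynomial
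$$\zeta\longmapsto\prod_{i=1}^r\big(1+(\zeta-1)T_i\big)$$
is contractive on the unit disc, and its coefficients are within $o(1)$ of those of a polynomial of degree less than $m$. Its derivative at $1$ is $\sum_iT_i$. By Bernstein's inequality, we can therefore fix $n$ and the $t_i$ so that $\norm{\sum_iT_i}\leq m$; that is,
\begin{equation}\label{thin}
\Big\|\sum_i\Phi_i(\beta_i)\Big\|\leq2m/K .
\end{equation}

With $\chi$ as in Lemma~\ref{onetarget} and $\gamma=4m/K$, define
\begin{gather*}
q_i=\chi((e_i-t_i)/\delta),\qquad c_i=(e_i-t_i-\delta)_+,\\
O_i=\sum_lx_{il}^*\Big(\sum_{j<i}\Phi_j(q_j)\Big)x_{il},\qquad z_i=c_i\big(c_i(\gamma-O_i)c_i\big)_+c_i,
\end{gather*}
and let $z=\sum_i[z_i]$. Suppose an irreducible representation $\pi$ does not vanish on all the $c_i$, and let $i$ be least with $\pi(c_i)\neq0$. For $j<i$ we have $\pi(q_j)\leq\pi(\beta_j)$. So $\norm{\pi(O_i)}<\gamma$ by \eqref{thin}, and $\pi(z_i)\neq0$. It follows that $x_i'\leq[c_i]\leq\infty z$ for every $i$.

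Let $\tau$ be a lower semicontinuous trace with $d_\tau(b)<\infty$, and let $w_i\in\her(z_i)$ be positive contractions. By construction,
$$w_i\leq q_i,\qquad w_i^{1/2}O_iw_i^{1/2}\leq\gamma w_i,\qquad w_i^{1/2}e_iw_i^{1/2}\geq w_i/4 .$$
So $W=\sum_i\Phi_i(w_i)\in\her(b')$ satisfies $\sum_i\tau(w_i)\leq4\tau(W)$ and
$$\tau(W^2)\leq\tfrac2K\tau(W)+2\sum_i\tau(w_i^{1/2}O_iw_i^{1/2})\leq\big(\tfrac2K+8\gamma\big)\tau(W).$$
Since $\tau(W)^2\leq d_\tau(b)\tau(W^2)$, we get
$$\sum_i\tau(w_i)\leq\frac{8+128m}{K}\,d_\tau(b)\leq\tfrac13d_\tau(b).$$
Taking the supremum over the $w_i$ gives $3\widehat z\leq\widehat y$.
\end{proof}

\begin{prop}\label{tamepure}
Let $B$ be a separable, nuclear, $(m,K)$-tame $C^*$-algebra. If no irreducible representation of $B$ has a non-zero compact operator in its image, then $\ndim B\leq1$.
\end{prop}

\begin{proof}
By \cite[Theorems~3.1 and~8.9]{TV24}, the hypothesis on representations implies that for $y'\ll y$ there are $x_1,\dots,x_r$ with $Kx_i\leq y$ and $y'\leq\sum_ix_i$. Together with (G), this verifies the hypothesis of Theorem~\ref{thiel}. Also, (C) and (R2) give
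\begin{equation}\label{C'}
(K+1)\widehat x\leq\widehat{y_i}\ \text{ for }1\leq i\leq m\quad\Longrightarrow\quad x\leq y_1+\dots+y_m .
\end{equation}

We claim there is a constant $L$ such that for all $y_0\ll y$ there are $w',c$ with $w'+c\leq y$, $\widehat{y_0}\leq L\widehat{w'}$, and $\widehat{y_0}\leq L\widehat c$. Choose $y_0\ll y_1\ll y_2\ll y_3\ll y$, and let $J=\max\{K+1,4m\}$. Theorem~\ref{thiel} gives $z$ with $J\widehat z\leq\widehat{y_2}$ and $\widehat{y_1}\leq(J+1)\widehat z$. Then $z\leq my$ by \eqref{C'}. By (R1), there are $z''\ll z'\ll z$ with $\widehat{y_0}\leq(J+2)\widehat{z''}$.

Write $y=[b]$. There are $s_1,\dots,s_m$ with $s_is_i^*\in\her(b)$ and $z'\leq[\sum_is_i^*s_i]\leq z$. The class $w=[\sum_is_is_i^*]$ satisfies $w\leq y$, $w\leq mz$, and $z'\leq mw$. Choose $w'\ll w$ with $z''\leq mw'$, so that $\widehat{y_0}\leq m(J+2)\widehat{w'}$. By (O5), there is $c$ with $w'+c\leq y\leq w+c$. Then
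$$\widehat y\leq\tfrac14\widehat{y_2}+\widehat c .$$
By (R2), $2ny_3\leq ny_2+4nc$ for some $n$. So (F) gives $y_3\leq\infty c$, and hence $\widehat{y_2}$ is finite wherever $\widehat c$ is. We may therefore subtract to get $\widehat{y_2}\leq\frac43\widehat c$. This proves the claim.

Iterating the claim and using (R1), we obtain a constant $L'$ such that for all $y'\ll y$ there are $w_1,\dots,w_m$ with $\sum_iw_i\leq y$ and $\widehat{y'}\leq L'\widehat{w_i}$. Combining this with (R1) and \eqref{C'} gives an integer $Q\geq2$ such that
$$Q\widehat x\leq\widehat y\quad\Longrightarrow\quad x\leq y .$$
Now let $x'\ll x$ and $k\geq1$. Theorem~\ref{thiel} gives $z$ with $kQ\widehat z\leq\widehat x$ and $\widehat{x'}\leq(kQ+1)\widehat z$. Then $kz\leq x$ and $x'\leq Q(kQ+1)z$. If $k=1$ and $\widehat x\leq\widehat{y_i}$, then also $z\leq y_i$. Thus both conditions of Theorem~\ref{blackbox} hold with $M=Q(Q+1)$.
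\end{proof}

\section{Removing Elementary Subquotients}\label{sec:elem}

We first bound the dimension of the spaces that parametrize elementary subquotients.

\begin{lem}\label{dimension}
Let $c\in A_+$ be smooth, and suppose its image $\bar c$ in a quotient $\bar A$ has $\her(\bar c)\cong C_0(Y)$. Then $\dim Y\leq\lfloor d\rfloor$.
\end{lem}

\begin{proof}
Let $q=\lfloor d\rfloor+1$ and suppose $\dim Y\geq q$. Then some compact subset of $Y$ has an essential map onto a $q$-cube, and the image of every nearby map contains a smaller cube. The smooth elements $\bar cx\bar c$ are dense in $C_0(Y)$. So, after an affine change of coordinates, there are commuting smooth self-adjoint elements $w_1,\dots,w_q\in\bar A$ whose joint spectrum contains $[0,2\pi]^q$. The $n^q$ unitaries $e^{ik\cdot w}$, for $k\in\{1,\dots,n\}^q$, are orthonormal for a state extending Lebesgue measure.

Fix $\epsilon>0$. Approximate the $w_j$ by elements of degree at most $n^{\epsilon/2}$, and the exponential by its Taylor polynomial of degree $Cn$. For large $n$, this puts each $e^{ik\cdot w}$ within $n^{-q-1}$ of the image of $V_{\lceil n^{1+\epsilon}\rceil}$. The approximants are linearly independent, so $n^q=O(n^{(1+\epsilon)d})$. This is false for small $\epsilon$.
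\end{proof}

By a \emph{complex} we mean a unital one-dimensional noncommutative CW complex. Complexes are semiprojective \cite{ELP98} and have nuclear dimension at most $1$ \cite{W04}. Given a complex $C$ and a unital $^*$-homomorphism $\sigma\colon C\to F$ into a finite dimensional algebra, the mapping cylinder
$$C_\sigma=\{(x,g)\in C\oplus C([0,1],F):g(0)=\sigma(x)\}$$
is again a complex: subdivide the edges of $C$ at the finitely many points on which $\sigma$ is supported. The next lemma attaches a cone to a complex inside $A$. Its tolerance does not depend on $F$.

\begin{lem}\label{attach}
For each complex $C$, finite set $\mathcal X\subset C$, and $\epsilon>0$, there are a finite set $\mathcal Y\subset C$ and $\delta>0$ with the following property. Let $\theta\colon C\to A$ and $\sigma\colon C\to F$ be unital $^*$-homomorphisms with $F$ finite dimensional. Let $\pi\colon C_0((0,1],F)\to A$ be a $^*$-homomorphism with
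$$\norm{\theta(x)\pi(\iota\otimes1)-\pi(\iota\otimes\sigma(x))}<\delta\qquad(x\in\mathcal Y).$$
Then there is a unital $^*$-homomorphism $\theta'\colon C_\sigma\to A$ with $\norm{\theta'(x,\sigma(x))-\theta(x)}<\epsilon$ for $x\in\mathcal X$ and $\theta'(0,\iota\otimes y)=\pi((2\iota-1)_+\otimes y)$ for $y\in F$.
\end{lem}

\begin{proof}
It suffices to find a unital $^*$-homomorphism $\theta_1$, close to $\theta$ on $\mathcal X$, such that $z=\theta_1(x)$ satisfies
\begin{equation}\label{acts}
z\pi(g)=\pi(\sigma(x)g),\quad\pi(g)z=\pi(g\sigma(x))\qquad\big(g\in C_0((\tfrac12,1],F)\big).
\end{equation}
Indeed, we then put $\theta'(x,g)=\theta_1(x)+\pi(\tilde g)$, where $\tilde g(t)=g((2t-1)_+)-\sigma(x)$.

Suppose no $(\mathcal Y,\delta)$ works. Take counterexamples $(\theta_n,\sigma_n,\pi_n)$ for which the errors tend to $0$ at every $x\in C$. Let $E$ be the $C^*$-algebra of pairs $((z_n),x)\in\ell^\infty(A)\oplus C$ such that $(z_n,x)$ satisfies \eqref{acts} for $\sigma_n$ and $\pi_n$, for every $n$. Let $I=E\cap(c_0(A)\oplus0)$. Choose a continuous $k\colon[0,1]\to[0,1]$ that is $0$ on $[0,\frac14]$ and $1$ on $[\frac12,1]$. Put $k_n=\pi_n(k\otimes1)$ and
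$$z_n(x)=(1-k_n)\theta_n(x)(1-k_n)+\pi_n\big((2k-k^2)\otimes\sigma_n(x)\big).$$
Then $((z_n(x)),x)\in E$ and $\norm{z_n(x)-\theta_n(x)}\to0$. This defines a $^*$-homomorphism $C\to E/I$. The ideal $I$ is the closure of the increasing union of the ideals of sequences supported in $\{1,\dots,n\}$. By semiprojectivity, the map lifts modulo one of these ideals. Its coordinates give the required $\theta_1$ for large $n$, a contradiction.
\end{proof}

Call a map $\alpha\colon A\to A$ \emph{layered} if $\alpha=\sum_{i=0}^{\lfloor d\rfloor}\theta_i\psi_i$, where each $\psi_i\colon A\to C_i$ is a completely positive map into a complex and each $\theta_i\colon C_i\to A$ is a unital $^*$-homomorphism. The following proposition can be applied any number of times without increasing the number of summands.

\begin{prop}\label{remove}
Let $\alpha$ be layered, let $\beta\colon A\to A$ be completely positive, let $\cF,\cG\subset A$ be finite, and let $\epsilon>0$. For $1\leq l\leq r$, let $c_l\in A_+$ be smooth and let $\Omega_l$ be a compact subset of the ideal generated by $c_l$. Then there are a positive contraction $h\in A$ and a layered map $\alpha'$ such that
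\begin{enumerate}[(i)]
\item $\norm{[h,g]}<\epsilon$ for $g\in\cG$;
\item $\norm{\alpha'(a)-\alpha(a)-h\beta(a)}<\epsilon$ for $a\in\cF$;
\item $\norm{\rho((1-h)z)}<\epsilon$ whenever $z\in\Omega_l$ and $\rho$ is an irreducible representation with $\operatorname{rank}\rho(c_l)\leq1$.
\end{enumerate}
\end{prop}

\begin{proof}
We may assume that $\cG$ is self-adjoint and contains $1$ and $\beta(\cF)$. It suffices to treat $r=1$. Indeed, suppose $(h_1,\alpha_1)$ handles the first $r-1$ indices with a smaller tolerance, and put $e=(1-h_1)^{1/2}$. Choose $(h_2,\alpha')$ for the last index, using $\alpha_1$, $e\beta(\cdot)e$, and $\cG\cup\{e\}$. Then $h=1-e(1-h_2)e$ works.

Write $c=c_1$, $\Omega=\Omega_1$, and $\alpha=\sum_i\theta_i\psi_i$. Let $\delta>0$ be small. Take $(\mathcal Y_i,\delta_i)$ from Lemma~\ref{attach} for $(C_i,\psi_i(\cF),\delta)$. The constants in $O(\delta)$ below depend only on $d$, $\cG$, and $\Omega$.

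Let $I$ be the intersection of the kernels of the irreducible representations $\rho$ with $\operatorname{rank}\rho(c)\leq1$, and let $\bar A=A/I$. Then $\her(\bar c)$ is commutative, say $C_0(Y)$. The ideal $J$ generated by $\bar c$ is the algebra of compact operators on the Hilbert $C_0(Y)$-module $\overline{\bar A\bar c}$. Let $\rho_y$ be the irreducible representation of $\bar A$ on the fiber $H_y$. Choose a positive contraction $v\in J$ such that $v^{1/2}$ commutes with $\cG$ up to $\delta$ and $\norm{(1-v)\bar z}<\delta$ for $z\in\Omega$. The set $Y_0=\{y:\norm{\rho_y(v)}\geq\delta\}$ is compact.

\emph{Local models.} Fix $y\in Y_0$ and $i$. By Voiculescu's theorem \cite{V76}, $\rho_y\theta_i$ is approximately unitarily equivalent to a direct sum of irreducible representations, and these are finite dimensional. So there are an isometry $W\colon\C^k\to H_y$ and a unital $^*$-homomorphism $\sigma\colon C_i\to M_k$ such that $\norm{(1-WW^*)\rho_y(v^{1/2})}<\delta$ and $\norm{\rho_y\theta_i(x)W-W\sigma(x)}<\delta_i/2$ for $x\in\mathcal Y_i$. Put $\kappa(g)=W^*\rho_y(v^{1/2}\bar gv^{1/2})W$. Extend $W$ to a continuous family of isometries $W(y')\colon\C^k\to H_{y'}$. For $y'$ in a neighborhood of $y$,
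\begin{align}
\norm{\rho_{y'}\theta_i(x)W(y')-W(y')\sigma(x)}&<\delta_i/2&&(x\in\mathcal Y_i),\label{loc1}\\
\norm{\rho_{y'}(v^{1/2}\bar gv^{1/2})-W(y')\kappa(g)W(y')^*}&=O(\delta)&&(g\in\cG).\label{loc2}
\end{align}
Shrink the neighborhood so that it works for all $i$.

\emph{Coloring.} By Lemma~\ref{dimension}, $Y_0$ is covered by finitely many open sets $U_j$, each inside one of these neighborhoods, which fall into $\lfloor d\rfloor+1$ families of pairwise disjoint sets (see \cite[Proposition~1.5]{KW04}). If $U_j$ is in the $i$th family, give it the local data $(W_j,\sigma_j,\kappa_j)$ for the index $i$. Taking direct sums over the $i$th family, we obtain a finite dimensional algebra $F_i$ and maps $\sigma^i\colon C_i\to F_i$ and $\kappa^i\colon A\to F_i$.

Let $f=(2\iota-1)_+$. Choose $t_j\in C_c(U_j,[0,1])$ so that $\sum_jf(t_j)$ is at most $1$ on $Y$ and equal to $1$ on $Y_0$. For $\lambda\in[0,1]$, define $\pi_i^\lambda\colon C_0((0,1],F_i)\to J$ by
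$$\rho_y\big(\pi_i^\lambda(g)\big)=W_j(y)\,g_j(\lambda t_j(y))\,W_j(y)^*$$
when $y$ lies in a set $U_j$ of the $i$th family, and by $0$ otherwise. Here $g_j$ is the $j$th component of $g$. By \eqref{loc1}, each $\pi_i^\lambda$ satisfies the hypothesis of Lemma~\ref{attach} in $\bar A$, with tolerance $\delta_i/2$. By \eqref{loc2}, the maps $H^\lambda(g)=\sum_i\pi_i^\lambda(f\otimes\kappa^i(g))$ satisfy
$$H^\lambda(g)=\Big(\sum_jf(\lambda t_j)\Big)v^{1/2}\bar gv^{1/2}+O(\delta)\qquad(g\in\cG).$$
Hence, uniformly in $\lambda$, we have $H^\lambda(g)=H^\lambda(1)\bar g+O(\delta)$ and $\norm{H^\lambda(1)}\leq1+O(\delta)$. Also $H^1(1)=v+O(\delta)$.

\emph{Lifting.} Let $(e_n)$ be a quasicentral approximate unit of $I$. The formula $\Gamma(\iota\otimes\bar a)=((1-e_n)a)_n$ defines a $^*$-homomorphism $\Gamma\colon C_0((0,1],\bar A)\to A_\infty$. It is an $A$-bimodule map, and modulo $I$ it is evaluation at $1$. Compose $\Gamma$ with $g\mapsto(\lambda\mapsto\pi_i^\lambda(g))$, lift by projectivity, and take a large coordinate. We get $^*$-homomorphisms $\pi_i\colon C_0((0,1],F_i)\to A$ satisfying the hypothesis of Lemma~\ref{attach}. Moreover, $H(g)=\sum_i\pi_i(f\otimes\kappa^i(g))$ satisfies
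$$H(g)=H(1)g+O(\delta),\qquad\norm{H(1)}\leq1+O(\delta),\qquad H(1)+I=v+O(\delta)$$
for $g\in\cG$.

Put $h=H(1)/\max\{1,\norm{H(1)}\}$. For small $\delta$, (i) follows by taking adjoints, and (iii) follows from the choice of $v$. Let $\theta_i'\colon(C_i)_{\sigma^i}\to A$ be given by Lemma~\ref{attach}, and define completely positive maps
$$\psi_i'(a)=\big(\psi_i(a),\ 1\otimes\sigma^i\psi_i(a)+\iota\otimes\kappa^i\beta(a)\big).$$
Then $\alpha'=\sum_i\theta_i'\psi_i'$ is layered, and $\alpha'(a)=\alpha(a)+H(\beta(a))+O(\delta)$ for $a\in\cF$. This gives (ii).
\end{proof}

\section{Proof of Theorem \ref{thmA}}\label{sec:thmA}

Fix a finite set of contractions $\cF\subset A$ containing $1$, and fix $\epsilon>0$. Let $D=C_0((0,1],A)$. This is an ideal of $C([0,1],A)$, so it is $(m,K)$-tame for some $m$ and $K$ by Proposition~\ref{growthtame}. We will construct cpc maps $\phi_j\colon D\to D$, where $\phi_j$ discards a fraction $1/j$ of the elementary subquotients seen at step $j$.

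\subsection*{The connecting maps}
For $\lambda\in[0,1]$, define $U_\lambda\colon D\to D$ by $(U_\lambda x)(t)=x(\lambda t)$. Suppose we are given a positive contraction $h_j\in A$ and a subdivision $(\lambda_i)$ of $[1-1/j,1]$, with piecewise linear partition of unity $(p_i)$. Put $r_j=1-h_j/j$ and
$$\phi_j(x)=\sum_ip_i(r_j)^{1/2}\,U_{\lambda_i}(x)\,p_i(r_j)^{1/2}.$$
This is a cpc map commuting with every $U_\lambda$. It has the form $\phi_j(\iota\otimes a)=\iota\otimes\gamma_j(a)$ on elementary tensors, where $\gamma_j\colon A\to A$ is cpc and $\gamma_j(1)=r_j$.

Take the subdivision fine enough, and then let $h_j$ commute closely enough with a large enough finite subset of $A$. On given finite sets and to within any given tolerance, we then have that $\phi_j$ is multiplicative, that $\gamma_j(a)=r_ja$, and that
\begin{equation}\label{slow}
\norm{\phi_j(x)-x}\leq\sup_{1-1/j\leq\lambda\leq1}\norm{U_\lambda x-x}.
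\end{equation}

Write $\phi_{k,j}=\phi_{k-1}\cdots\phi_j$, and define $\phi_{\infty,j}\colon D\to D_\infty$ by $\phi_{\infty,j}(x)=(\phi_{k,j}(x))_{k>j}$. Suppose that each $\phi_k$ with $k\geq j$ is multiplicative to within $2^{-k}\delta$ on the image of a finite set $G\subset D$. Then every $\phi_{k,j}$, including $\phi_{\infty,j}$, is multiplicative to within $\delta$ on $G$.

Consider a strict inequality $\norm{P(x_1,\dots,x_l)}<t$, where the $x_i$ are matrices over $D$ and $P$ is built from $^*$-algebra operations and continuous functional calculus. By choosing $G$ and $\delta$ suitably, we can ensure that it remains true when each $x_i$ is replaced by $\phi_{\infty,j}(x_i)$. We call this \emph{protecting the inequality from step $j$}. If finitely many inequalities are protected from each step, then each $\phi_k$ has only finitely many requirements to meet.

\subsection*{The induction}
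Fix a dense sequence $(x^{(i)})$ of positive matrices over $D$, containing a dense subset of $D_+$, and put
$$X_j=\{\phi_{j,k}(x^{(i)}):i,k\leq j\}.$$
For $a\in A$, put $a_j=\gamma_{j-1}\cdots\gamma_1(a)$, with $a_1=a$. Along with the $\phi_j$, we construct layered maps $\alpha_j$, starting with $\alpha_1=0$. Step $j$ has three parts.

(1) Require that all $\phi_{k,j}$ be multiplicative to within $1/j$ on the entries of $X_j$. Next, consider the finitely many instances of (C), (G), and (F) in $\Cu(D)$ whose hypotheses hold, whose given classes have the form $[(x-q)_+]$ with $x\in X_j$ and $q\in\frac1{j!}\mathbb Z\cap[0,j]$, and whose given integers are at most $j$. After the given classes on the left of each conclusion are cut down by a further $1/j$, that conclusion is witnessed by finitely many strict inequalities. In (G), we take $z$ to be the class of a cutdown of a matrix over $D$. Protect these inequalities from step $j$.

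(2) Let $x\in X_j\cap D$. Cover $[0,1]$ by finitely many closed intervals, on each of which $x(t)$ is within $1/20$ of a fixed smooth self-adjoint element. Applying a smooth function that is positive exactly on $(3/8,\infty)$, we get for each interval a smooth $c\in A_+$ with
$$(x(t)-\tfrac12)_+\precsim c\precsim(x(t)-\tfrac14)_+$$
throughout that interval. Apply Proposition~\ref{remove} to all these elements $c$, to the compact sets traced out by $(x(t)-\frac12)_+$, to $\alpha_j$, and to $\beta(a)=a_j/j$. We obtain $\alpha_{j+1}$ and $h_j$. We choose $h_j$ so nearly central that $\phi_j$ meets all its requirements and \eqref{slow} holds to within $1/j$ on $X_j\cap D$. We also arrange that, for $a\in\cF$,
$$\norm{a_{j+1}-r_ja_j}<2^{-j}\epsilon,\qquad\norm{\alpha_{j+1}(a)-\alpha_j(a)-h_ja_j/j}<2^{-j}\epsilon,$$
and that for $x\in X_j\cap D$ and every irreducible representation $\rho$ of $D$,
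\begin{equation}\label{killed}
\operatorname{rank}\rho\big((x-\tfrac14)_+\big)\leq1\quad\Longrightarrow\quad\norm{\rho\big((1-h_j)(x-\tfrac12)_+\big)}<1/j .
\end{equation}
Summing the first two estimates over the steps gives
\begin{equation}\label{split}
\norm{a-\alpha_j(a)-a_j}<2\epsilon\qquad(a\in\cF,\ j\geq1).
\end{equation}

(3) Let $x\in X_j\cap D$ and $g=(x-\frac14)_+$. By \eqref{killed}, $(1-h_j)(x-\frac12)_+$ is within $1/j$ of the ideal generated by the commutators of $\her(g)$. So there are finitely many $y_l,y_l',u_l,u_l'\in D$ with
\begin{equation}\label{commutators}
\Big\|\big(\iota\otimes(1-h_j)\big)(x-\tfrac12)_+-\sum_ly_l[gu_lg,gu_l'g]y_l'\Big\|<2/j .
\end{equation}
Protect this inequality from step $j+1$, viewing $g$ and $(x-\frac12)_+$ as functions of $x$.

\subsection*{The limit}
By (1), $(D,\phi_j)$ is a generalized inductive system in the sense of \cite{BK97}. Its limit
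$$B=\overline{\bigcup\nolimits_j\phi_{\infty,j}(D)}\subset D_\infty$$
is a separable $C^*$-algebra. It is nuclear by \cite[Proposition~5.1.3]{BK97}, since $D$ is nuclear and the connecting maps are cpc. The sets $\phi_{\infty,j}(X_j)$ increase, and their union is dense in the positive matrices over $B$.

\begin{lem}\label{Btame}
The algebra $B$ is $(m,K)$-tame.
\end{lem}

\begin{proof}
Suppose the hypothesis of (C), (G), or (F) holds in $\Cu(B)$. It is enough to prove the conclusion after an arbitrarily small cutdown of its left side. By compact containment and density, we may assume that the hypothesis is a finite list of inequalities between sums of classes $[(\phi_{\infty,k}(x)-q)_+]$, with $x\in X_k$ and $q$ rational. After a small cutdown of their left sides, these inequalities are witnessed by matrices over $B\subset D_\infty$. The coordinates of the witnesses show that, after another small cutdown, the same inequalities hold in $\Cu(D)$ for the elements $\phi_{j,k}(x)\in X_j$, for all large $j$. This is one of the instances treated in (1) at step $j$. Its protected conclusion is the desired conclusion in $\Cu(B)$.
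\end{proof}

\begin{lem}\label{Bscattered}
No irreducible representation of $B$ has a non-zero compact operator in its image.
\end{lem}

\begin{proof}
Otherwise, there are an irreducible representation $\pi$ and $z\in B_+$ such that $\pi(z)$ is the projection onto a unit vector $\xi$. Put
$$\omega_j(x)=\langle\pi\phi_{\infty,j}(x)\xi,\xi\rangle,\qquad\mu_j=\omega_j(\iota\otimes1)\leq1.$$
Since $\phi_j(\iota\otimes1)=\iota\otimes r_j$, we have
\begin{equation}\label{increment}
\mu_{j+1}-\mu_j=\frac1j\,\omega_{j+1}(\iota\otimes h_j).
\end{equation}
Thus $\mu_j$ increases to a limit $\mu$. Some $\omega_j$ is non-zero and $\iota\otimes1$ is strictly positive, so $\mu>0$.

Let $0<\delta<1/8$ be small compared with $\mu$. Choose $x\in X_k\cap D$ with $\norm{\phi_{\infty,k}(x)-z}<\delta$, and put $x_j=\phi_{j,k}(x)$. The connecting maps are contractive and commute with $U_\lambda$, so $\norm{U_\lambda x_j-x_j}\leq\norm{U_\lambda x-x}$. By \eqref{slow}, $\norm{x_{j+1}-x_j}\to0$. Hence, for large $j$, the operator $T_j=\pi\phi_{\infty,j+1}(x_j)$ is within $2\delta$ of $\pi(z)$.

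In particular, $(T_j-\frac14)_+$ has rank at most $1$. So all the commutators in the protected form of \eqref{commutators} vanish under $\pi$, and
$$\big\|\pi\phi_{\infty,j+1}\big(\iota\otimes(1-h_j)\big)\,(T_j-\tfrac12)_+\big\|<2/j .$$
If $\delta$ is small enough, then $(T_j-\frac12)_+\xi$ is within $\mu/10$ of $\xi/2$. Therefore $\omega_{j+1}(\iota\otimes(1-h_j))\leq\mu/5+4/j$, and so $\omega_{j+1}(\iota\otimes h_j)\geq\mu/2$ for large $j$. Since $\sum_j1/j$ diverges, \eqref{increment} contradicts $\mu_j\leq1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
By Lemmas~\ref{Btame} and~\ref{Bscattered} and Proposition~\ref{tamepure}, $\ndim B\leq1$. The map $a\mapsto\phi_{\infty,1}(\iota\otimes a)$ is cpc from $A$ to $B$. Evaluation at $1$ gives a $^*$-homomorphism $B\to A_\infty$, and the composition sends $a$ to $(a_j)_j$.

Take a two-colored approximation of the image of $\cF$ in $B$. Map its two order zero maps into $A_\infty$, lift them to $\ell^\infty(A)$, and pass to a large coordinate $j$. This produces cpc maps $\psi_0,\psi_1$ from $A$ into finite dimensional algebras and cpc order zero maps $\chi_0,\chi_1$ back into $A$, with
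$$\norm{a_j-\chi_0\psi_0(a)-\chi_1\psi_1(a)}<\epsilon\qquad(a\in\cF).$$

The layered map $\alpha_j$ is a sum of $\lfloor d\rfloor+1$ completely positive maps. Each has norm at most $1+2\epsilon$, by \eqref{split} with $a=1$. Each takes values in a subalgebra of $A$ that is a quotient of a complex and so has nuclear dimension at most $1$. Divide these maps by $1+2\epsilon$ and compose them with two-colored approximations of those subalgebras. By \eqref{split}, we have approximated $\cF$ to within $O(\epsilon)$ using $2(\lfloor d\rfloor+1)+2$ colors. Hence $\ndim A\leq2\lfloor d\rfloor+3$.
\end{proof}

\end{document}
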